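\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\operatorname{OPT}}
\newcommand{\pg}{\ensuremath{\operatorname{PG}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{History-independent online matching under local recourse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bipartite matching with recourse when the outcome may not depend on the order of the input. Vertices arrive or depart one at a time, there are at most $n$ of them, and offline vertices have weights in $[1,W]$. An algorithm is \emph{history independent} if the distribution of its matching is a function of the current graph.

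Our main result is a history-independent algorithm, Priced-Gibbs (\pg), that is $(1-\eps)$-competitive and changes the partners of
\[
O\bigl(\eps^{-3/2}\log^2(nW/\eps)\bigr)
\]
vertices per update in expectation. Every algorithm with this ratio needs $\Omega(1/\eps)$. Under online arrivals, each individual vertex, on either side, changes partner only $O(\eps^{-1}\log^2(nW/\eps))$ times in expectation. The first bound is also a bound on the \emph{sensitivity} of approximate bipartite matching. The earlier bounds known to us are at least exponential in $1/\eps$ or polynomial in $n$, even without weights.

The proof rests on an inequality for alternating paths between two independent random matchings: such a path is not much more likely to visit a vertex than to end there. We also treat graphs that satisfy Hall's condition with slack $\eps$. For them we keep every online vertex matched, with similar recourse.
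\end{abstract}

\section{Introduction}

In \emph{online bipartite matching}, the offline side $L$ of a graph $G=(L,R,E)$ is given, and the vertices of $R$ are revealed one at a time with their edges. If matches are final, the best competitive ratio is $1/2$ for deterministic algorithms and $1-1/e$ for randomized ones~\cite{KVV}. \emph{Recourse}, the right to revise earlier matches, removes these barriers. The question then becomes how small the revisions can be.

\paragraph{Local recourse.}
There are two natural measures of locality. The first is the size of one update. Augmenting paths of length $O(1/\eps)$ give ratio $1-\eps$~\cite{SKLA}. The second is the burden on one vertex. Llancam\'an and Soto~\cite{LS} give every vertex a reassignment budget and find the optimal deterministic ratios for paths of length $3$, including two cases with offline weights.

\paragraph{Dependence on history.}
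These algorithms only augment, so a matched vertex stays matched. When two vertices compete for a single neighbor, the earlier one keeps it forever. This rewards early arrival and lets the matching reveal the past. It is also why augmentation fails when online vertices carry weights~\cite{LS}.

We ask for the opposite behavior: the distribution of the matching should be determined by the current graph. A canonical maximum matching has this property, but one update can change all of it. Random greedy matching has it too, with constant expected recourse~\cite{CHK}, but its ratio is $1/2$.

Our question is whether history independence and ratio $1-\eps$ can be achieved together, at a cost polynomial in $1/\eps$ under both measures of locality. We show that they can, up to logarithmic factors in $n$.

\subsection{Our results}

All guarantees are in expectation, for an input fixed in advance. We write $n$, $\Delta$ and $W$ for bounds on the number of vertices, the degree and the weights.

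\paragraph{Near-optimal matchings.}
The algorithm \emph{Priced-Gibbs} (\pg) is history independent and has the following properties (Theorem~\ref{thm:main}).
\begin{itemize}
\item It is $(1-\eps)$-competitive for offline-vertex-weighted matching.
\item An arrival or departure on either side changes $O(\eps^{-3/2}\log^2(nW/\eps))$ vertices. It also changes $O(\eps^{-2}\log^{5/2}(2\Delta W/\eps))$ vertices, a bound that is free of $n$.
\item Over a whole sequence of online arrivals, each vertex is changed $O(\eps^{-1}\log^2(2\Delta W/\eps))$ times.
\end{itemize}
Since both sides may be updated, the first two properties also hold when the weights are on the online side instead.

The algorithm keeps a sample from a Gibbs distribution on matchings. Each offline vertex has a price that rises as the vertex becomes less likely to be free. The prices keep every offline vertex free with probability at least $\delta$, where $\delta$ is slightly smaller than $\eps$.

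The main tool is the \emph{visiting lemma} (Lemma~\ref{lem:visit}). It bounds the probability that an alternating path visits a vertex by the probability that it ends there, divided by the probability that the vertex is free. A path has only one far end, so the paths we use visit about $1/\delta$ offline vertices. The number of paths needed to follow the prices is then bounded through an electrical flow.

\paragraph{Sensitivity.}
The sensitivity of a randomized algorithm is the largest earth mover's distance between its outputs on two graphs that differ in one edge. Our bounds on one update are bounds on sensitivity (Corollary~\ref{cor:sens}). To our knowledge, they are the first for ratio $1-\eps$ that are polynomial in $1/\eps$ and $\log n$.

\paragraph{Lower bound and limits.}
Some update must change $\Omega(1/\eps)$ vertices (Proposition~\ref{prop:lower}), so the cost per update is optimal up to $\eps^{-1/2}$ and logarithmic factors. We do not close this gap, and our proof needs the graph to be bipartite. An update of \pg{} may use several alternating paths and may free a matched vertex. Thus \pg{} lies outside the augmentation-only model of~\cite{LS}, as any competitive history-independent algorithm must.

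\paragraph{Matching every online vertex.}
Suppose that $|N(A)|\ge(1+\eps)|A|$ always holds for all $A\subseteq R$. A variant of \pg{} then matches all of $R$, with $O(\eps^{-3/2}\log^{3/2}(n/\eps))$ changes per update (Theorem~\ref{thm:slack}).

\subsection{Related work}

\paragraph{Replacements and budgets.}
A maximum matching can be maintained under online arrivals with $O(\log^2 n)$ amortized replacements~\cite{BHR}, and $\Omega(\log n)$ are needed~\cite{GKKV}. The upper bound is tight if an adversary may replace the matching between arrivals~\cite{BBPSZ}. Bosek et al.~\cite{BLSZ} obtain ratio $1-\eps$ with $O(1/\eps)$ amortized replacements, and Gupta, Kumar and Stein~\cite{GKS} treat load balancing with slack. The matchings of these algorithms depend on the arrival order.

\paragraph{History independence and sensitivity.}
Our notion is weak history independence in the sense of Naor and Teague~\cite{NT}. Varma and Yoshida~\cite{VY} introduced average sensitivity for graph algorithms. For ratio $1-\eps$, their bound is polynomial in $n$. Yoshida and Zhou~\cite{YZhou} obtain worst-case sensitivity that is independent of $n$ but triply exponential in $1/\eps$.

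The closest work is by Yoshida and Zhang~\cite{YZhang}. They sample from a Gibbs distribution with one global parameter and obtain sensitivity $\Delta^{O(1/\eps)}$. For unbounded degree they obtain $\sqrt n\,(\eps^{-1}\log n)^{O(1/\eps)}$. The results of~\cite{VY,YZhou,YZhang} also cover non-bipartite graphs. The use of Gibbs sampling for sensitivity comes from~\cite{YZhang}. We add the adaptive prices, the visiting lemma and the flow analysis.

\paragraph{Tools.}
The path formula for covariances and the recursion for partition functions are classical~\cite{HL,Godsil}, as is coupling along paths of disagreement~\cite{vdB}. We reprove what we use. Our prices resemble those of proportional allocation~\cite{AZM} and multiplicative auctions~\cite{ZH}. The entropy estimate in Lemma~\ref{lem:update} is of a kind used for random walks~\cite{BDKY}, and Section~\ref{sec:slack} uses an expansion argument in the style of~\cite{BHR,GKS}.

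\section{Preliminaries and Baseline Techniques}

\subsection{Model and coupling template}

\begin{definition}[Instances]
An instance is a sequence of bipartite graphs $G=(L,R,E)$ that starts with the empty graph. Each step, called an \emph{update}, inserts or deletes one vertex with its edges. We call $L$ offline and $R$ online. Each offline vertex $x$ has a weight $w(x)\in[1,W]$. Every graph has at most $n\ge2$ vertices and degree at most $\Delta\le n$, and $n,\Delta,W$ are known. An instance is \emph{online} if $L$ is inserted first and all later updates are insertions into $R$.
\end{definition}

\begin{definition}[Ratio, recourse and history independence]
After each update, an algorithm outputs a matching $M$. Let $w(M)$ be the weight of the offline vertices it covers, and let $\opt$ be the largest possible value. The algorithm is \emph{$\rho$-competitive} if $\E\,w(M)\ge\rho\opt$ at all times. An update \emph{changes} a vertex if that vertex gains, loses or switches its partner. The algorithm is \emph{history independent} if the distribution of $M$ depends only on the current weighted graph.
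\end{definition}

To specify such an algorithm, it suffices to give a distribution $\mu_G$ for every graph $G$ and a coupling of $\mu_{G-j}$ and $\mu_G$ for every vertex $j$. When $j$ is inserted or deleted, the algorithm draws the new matching from this coupling, conditioned on the old matching. By induction, its matching always has distribution $\mu_G$.

\subsection{Gibbs distributions and switching}

Give each vertex $v$ of $G$ an \emph{activity} $\lambda_v>0$. For an induced subgraph $H$, let
\[
Z(H)=\sum_{M\text{ matching of }H}\ \prod_{v\in V(H)\text{ free in }M}\lambda_v .
\]
Splitting according to the partner of $v$ gives
\begin{equation}\label{eq:rec}
Z(H)=\lambda_vZ(H-v)+\sum_{t\in N_H(v)}Z(H-v-t).
\end{equation}
The \emph{Gibbs distribution} $\mu$ picks a matching of $G$ with probability proportional to its term in $Z(G)$. The \emph{vacancy} of $v$ is
\[
u_v=\Pr[v\text{ is free}]=\lambda_vZ(G-v)/Z(G).
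\]

Let $M$ and $M'$ be independent samples from $\mu$. \emph{Switching} a component $P$ of $M\sd M'$ replaces the pair by $(M\sd P,M'\sd P)$. This operation is an involution and preserves $\mu(M)\mu(M')$.

If $v$ is free in $M$ and matched in $M'$, its component is a path $P_v$ that starts at $v$. For distinct vertices $v,x$, on any sides, define
\begin{align*}
c_{vx}&=\Pr[\,v\text{ is free in }M\text{ and matched in }M',\text{ and }P_v\text{ ends at }x\,],\\
q_{vx}&=\Pr[\,v\text{ is free in }M\text{ and matched in }M',\text{ and }P_v\text{ contains }x\,].
\end{align*}
We put $c_{vv}=0$, so that $\sum_xc_{vx}=u_v(1-u_v)$.

\begin{lemma}[Path formulas]\label{lem:paths}
Let $v\ne x$, and let $\pi$ range over the paths from $v$ to $x$ in $G$.
\begin{enumerate}[label=(\alph*), leftmargin=*]
\item We have
\[
c_{vx}=\frac{\lambda_v\lambda_x}{Z(G)^2}\sum_\pi Z(G-\pi)^2,
\qquad
q_{vx}=\frac{\lambda_v}{Z(G)^2}\sum_\pi Z(G-\pi)\,Z(G-\pi+x).
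\]
In particular, $c_{vx}=c_{xv}$.
\item The covariance of the events ``$v$ is free'' and ``$x$ is free'' is $-c_{vx}$ if $v$ and $x$ are on the same side, and $+c_{vx}$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The path $\pi$ is an initial segment of $P_v$ exactly when $v$ is free in $M$ and the edges of $\pi$ alternate between $M'$ and $M$, starting with $M'$. Outside $\pi$, the matching that contains the last edge of $\pi$ is an arbitrary matching of $G-\pi$. The other one is an arbitrary matching of $G-\pi+x$, and $P_v$ ends at $x$ exactly when it leaves $x$ free. Summing over $\pi$ gives both formulas.

(b) Let $f_v(M)$ indicate that $v$ is free in $M$. The covariance is $\E[f_v(M)(f_x(M)-f_x(M'))]$. A pair contributes only if $v$ is free in $M$ and $x$ is an end of a path component $P$. If $v\notin P$, switching $P$ reverses the sign, so these pairs cancel. If $v\in P$, then $P=P_v$. In that case $x$ is free in $M$ if $P$ has odd length, and free in $M'$ if $P$ has even length.
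\end{proof}

\subsection{The visiting lemma}

If a path stopped at each vertex $x$ that it reached with probability $u_x$, we would have $c_{vx}=u_xq_{vx}$. Reaching $x$ along a particular path can make $x$ much less likely to be free. The next lemma shows that this loss disappears after averaging over the paths.

\begin{lemma}[Visiting lemma]\label{lem:visit}
In a bipartite graph with arbitrary positive activities, all distinct vertices $v,x$ satisfy
\[
q_{vx}\le c_{vx}/u_x .
\]
\end{lemma}

\begin{proof}
We may assume that some path joins $v$ to $x$. Let $H=G-x$. For $z\ge0$, write $Z_z$ for the partition function after adding $z$ to the activity of every neighbor of $x$. A prime denotes the derivative in $z$. By~\eqref{eq:rec}, every induced subgraph $F$ of $H$ satisfies
\begin{equation}\label{eq:addx}
Z_z(F+x)=\lambda_xZ_z(F)+Z_z'(F).
\end{equation}
Let $S(z)=\sum_\pi Z_z(G-\pi)^2$, where $\pi$ ranges over the paths from $v$ to $x$. Lemma~\ref{lem:paths}(a) and~\eqref{eq:addx} give
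\[
\frac{q_{vx}}{c_{vx}}=1+\frac{S'(0)}{2\lambda_xS(0)},
\qquad
\frac1{u_x}=1+\frac{Z_0'(H)}{\lambda_xZ_0(H)} .
\]
It therefore suffices to show that $S(z)/Z_z(H)^2$ is nonincreasing in $z$.

For an induced subgraph $F$ of $H$ and a vertex $t$ of $F$, put $\rho_t^F(z)=Z_z(F-t)/Z_z(F)$. Let $\rho=\rho_v^H$. Apply Lemma~\ref{lem:paths} with the shifted activities. It says that
\[
Z_z(G-v)Z_z(G-x)-Z_z(G)Z_z(G-v-x)=\pm S(z),
\]
with the plus sign exactly when $v$ and $x$ are on the same side. By~\eqref{eq:addx}, the left side equals
\[
Z_z'(H-v)Z_z(H)-Z_z'(H)Z_z(H-v)=Z_z(H)^2\rho'(z).
\]
Hence $S(z)/Z_z(H)^2=\pm\rho'(z)$. We must show that $\rho$ is concave if $v$ is on the side of $x$, and convex otherwise.

We prove by induction on $|V(F)|$ that $\rho_t^F$ is concave for $t$ on the side of $x$, and that $1/\rho_t^F$ is concave for $t$ on the other side. By~\eqref{eq:rec},
\[
\frac1{\rho_t^F}=\lambda_t(z)+\sum_{r\in N_F(t)}\rho_r^{F-t},
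\]
where $\lambda_t(z)$ is the shifted activity of $t$.
\begin{itemize}[leftmargin=*]
\item If $t$ is not on the side of $x$, then $\lambda_t(z)$ is affine and every $\rho_r^{F-t}$ is concave. So $1/\rho_t^F$ is concave.
\item If $t$ is on the side of $x$, then $\lambda_t$ is constant. Thus $\rho_t^F=(\sum_i1/a_i)^{-1}$, where the $a_i$ are the positive concave functions $1/\lambda_t$ and $1/\rho_r^{F-t}$. The map $(a_i)\mapsto(\sum_i1/a_i)^{-1}$ is concave and increasing on positive vectors. So $\rho_t^F$ is concave.
\end{itemize}
The reciprocal of a positive concave function is convex, which completes the proof.
\end{proof}

\subsection{Changing the activities}

Suppose that the activities are continuously differentiable functions of a parameter $\tau\in[\tau_0,\tau_1]$. Define the \emph{potential} of a vertex by
\[
\phi_v=\frac{d\ln\lambda_v}{d\tau}\quad(v\in L),
\qquad
\phi_v=-\frac{d\ln\lambda_v}{d\tau}\quad(v\in R).
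\]
The derivative of $u_x$ with respect to $\ln\lambda_v$ is the covariance of the events that $x$ and $v$ are free. Lemma~\ref{lem:paths}(b) and the identity $\sum_vc_{vx}=u_x(1-u_x)$ give
\begin{equation}\label{eq:response}
\frac{du_x}{d\tau}=\sum_vc_{vx}(\phi_x-\phi_v)\quad(x\in L),
\qquad
\frac{du_y}{d\tau}=\sum_vc_{vy}(\phi_v-\phi_y)\quad(y\in R).
\end{equation}
So the numbers $c_{vx}$ act as conductances. The next lemma bounds recourse by the currents that they carry.

\begin{lemma}[Transport lemma]\label{lem:transport}
There is a coupling of the Gibbs distributions at $\tau_0$ and $\tau_1$ under which every vertex $x$, on either side, is changed with probability at most
\[
\int_{\tau_0}^{\tau_1}\frac1{u_x}\sum_vc_{vx}\,|\phi_v-\phi_x|\,d\tau .
\]
\end{lemma}

\begin{proof}
Let $\sigma(M)$ be the sum of $d\ln\lambda_v/d\tau$ over the vertices free in $M$. Then $d\mu(M)/d\tau=\mu(M)(\sigma(M)-\E\sigma)$. For a component $P$ of $M\sd M'$, let $g(M,P)=\sigma(M\sd P)-\sigma(M)$. If $P$ is a cycle, then $g=0$. If $P$ is a path with ends $v$ and $v'$, then $|g|=|\phi_v-\phi_{v'}|$, whether or not the ends are on the same side.

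We run a continuous-time Markov chain on matchings, started from $\mu$ at time $\tau_0$. For every matching $M'$ and every component $P$ of $M\sd M'$, the chain jumps from $M$ to $M\sd P$ at rate $\mu(M')\max\{g(M,P),0\}$.

Switching $P$ preserves $\mu(M)\mu(M')$ and reverses the sign of $g$. Hence, if the current law is $\mu$, the net flow of probability into $M$ is
\[
-\mu(M)\sum_{M'}\mu(M')\sum_Pg(M,P)
=\mu(M)\sum_{M'}\mu(M')\bigl(\sigma(M)-\sigma(M')\bigr)
=\frac{d\mu(M)}{d\tau}.
\]
The forward equation has a unique solution, so the chain has law $\mu$ at all times. Its first and last states form the coupling.

By switching again, the jumps that change $x$ occur at expected rate $\frac12\E|g(M,P)|$. Here $P$ is the component that contains $x$, and $g=0$ if there is none. The triangle inequality bounds $|g(M,P)|$ by the sum of $|\phi_v-\phi_x|$ over the ends $v\ne x$ of $P$. A given $v\neq x$ is an end of $P$ with probability $2q_{vx}$. The rate is thus at most $\sum_{v\ne x}q_{vx}|\phi_v-\phi_x|$, and Lemma~\ref{lem:visit} finishes the proof.
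\end{proof}

\section{The Priced-Gibbs Algorithm}

\subsection{Algorithm overview}

Lemma~\ref{lem:transport} is useful when the offline vacancies are not too small. We enforce this with prices. Fix an online activity $a>0$, base activities $b_x>0$ for $x\in L$, and parameters $K\ge1$ and $\delta\in(0,1/2)$.

\begin{definition}[Equilibrium]
Given prices $p_x>0$, let $\lambda_x=b_xe^{p_x}$ for $x\in L$ and $\lambda_y=a$ for $y\in R$. The prices form an \emph{equilibrium} if
\begin{equation}\label{eq:eq}
p_x=K(\delta/u_x)^2\qquad\text{for all }x\in L.
\end{equation}
We write $\mu_G$ for the Gibbs distribution at equilibrium. The graph $G$ is \emph{safe} if $u_x\ge\delta$, or equivalently $p_x\le K$, for all $x\in L$.
\end{definition}

\begin{lemma}\label{lem:exists}
The equilibrium exists and is unique. The same holds if one vertex $j$ has a prescribed activity $\lambda_j$ and~\eqref{eq:eq} is imposed only on $L\setminus\{j\}$. In that case the prices depend smoothly on $\lambda_j$, and the distribution tends to $\mu_{G-j}$ as $\lambda_j\to\infty$.
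\end{lemma}

\begin{proof}
The equations say that the gradient of
\[
\Phi(p)=\ln Z(G)-2\delta\sqrt K\sum_x\sqrt{p_x}
\]
vanishes, where $x$ ranges over the priced vertices. The Hessian of $\ln Z(G)$ is a covariance matrix, so the Hessian of $\Phi$ is positive definite. The empty matching shows that $\ln Z(G)\ge\sum_xp_x-O(1)$, so $\Phi\to\infty$ as $p\to\infty$. Also $\partial\Phi/\partial p_x\to-\infty$ as $p_x\to0$. Hence $\Phi$ has a unique critical point, its minimum.

By~\eqref{eq:rec}, $\Phi-\ln\lambda_j$ is a smooth function of $p$ and $1/\lambda_j$. At $1/\lambda_j=0$ it is the corresponding function for $G-j$. The implicit function theorem gives the remaining claims.
\end{proof}

\begin{definition}[Priced-Gibbs]
For $\eps\in(0,1)$, put
\[
\eta=\frac\eps3,\qquad \ell=\ln\frac W\eta,\qquad \delta=\frac\eta{\sqrt{2\ell}},\qquad
\gamma=\frac1\eta\ln\frac{\Delta+1}\delta,\qquad K=2\gamma\ell,
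\]
and take $a=\eta^\gamma$ and $b_x=w(x)^{-\gamma}$. The algorithm \pg{} maintains a sample from $\mu_G$, using the couplings of Lemma~\ref{lem:update} below.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\Lambda=\log(2\Delta W/\eps)$. The algorithm \pg{} is history independent and satisfies the following.
\begin{enumerate}[label=(\alph*), leftmargin=*]
\item It is $(1-\eps)$-competitive.
\item The expected number of vertices changed by any one update is
\[
O\Bigl(\min\bigl\{\eps^{-3/2}\log^2(nW/\eps),\ \eps^{-2}\Lambda^{5/2}\bigr\}\Bigr).
\]
\item On an online instance, every vertex is changed $O(\eps^{-1}\Lambda^2)$ times in expectation.
\end{enumerate}
\end{theorem}

We first bound the recourse for arbitrary parameters, assuming that all graphs are safe. We then prove safety and the ratio for the parameters of \pg.

\subsection{The cost of one update}

\begin{lemma}\label{lem:update}
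Suppose that $G-j$ and $G$ are safe. Write $p,u$ for the equilibrium of $G-j$ and $p',u'$ for that of $G$. There is a coupling of $\mu_{G-j}$ and $\mu_G$ with the following properties.
\begin{enumerate}[label=(\alph*), leftmargin=*]
\item An offline vertex $x\ne j$ is changed with probability at most $2|p_x'-p_x|+|\ln(u_x'/u_x)|$. An online vertex $y\ne j$ is changed with probability at most $|\ln(u_y'/u_y)|$.
\item If $j$ is online, then $p_x'\ge p_x$, $u_x'\le u_x$ and $u_y'\ge u_y$ for all such $x$ and $y$.
\item The expected number of changed vertices is $O\bigl(\delta^{-1}\min\{K,\sqrt{K\log(nK/\delta)}\}\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=L\setminus\{j\}$ and $Y=R\setminus\{j\}$. Give $j$ the activity $e^{-\tau}$ and keep the prices on $X$ in equilibrium. Let $\tau_1$ be the value at which $j$ has its equilibrium activity in $G$. By Lemma~\ref{lem:exists}, the distribution is $\mu_G$ at $\tau_1$ and tends to $\mu_{G-j}$ as $\tau\to-\infty$.

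Apply Lemma~\ref{lem:transport} on $[\tau_0,\tau_1]$, and take a limit point of the couplings as $\tau_0\to-\infty$. The resulting coupling satisfies the bound of that lemma, with the integral taken over $(-\infty,\tau_1]$.

\medskip\noindent\textbf{The potentials.}
Put $\psi=\phi$ if $j$ is online and $\psi=-\phi$ if $j$ is offline. Then $\psi_j=1$, and $\psi_y=0$ for $y\in Y$. For $x\in X$ we have $\phi_x=dp_x/d\tau$. Differentiating~\eqref{eq:eq} gives
\[
\frac{du_x}{d\tau}=-h_x\phi_x,\qquad\text{where }h_x=\frac{u_x}{2p_x}>0.
\]
Together with~\eqref{eq:response}, this yields
\begin{equation}\label{eq:laplace}
\sum_vc_{vx}(\psi_v-\psi_x)=h_x\psi_x\qquad(x\in X).
\end{equation}
It follows that $0\le\psi_x\le1$. Indeed, at a maximum above $1$ the left side would be nonpositive and the right side positive. A negative minimum is excluded in the same way.

Thus $p_x$ and $u_x$ are monotone in $\tau$ for $x\in X$. By~\eqref{eq:response}, so is $u_y$ for $y\in Y$. The directions are those stated in (b). Since both graphs are safe, monotonicity also shows that $u_x\ge\delta$ and $p_x\le K$ for all $x\in X$ and all $\tau\le\tau_1$.

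\medskip\noindent\textbf{One vertex.}
For $x\in X$, the integrand in Lemma~\ref{lem:transport} is at most
\[
\frac1{u_x}\sum_vc_{vx}(\psi_v+\psi_x)
=2(1-u_x)\psi_x+\frac{h_x\psi_x}{u_x}
\le2\Bigl|\frac{dp_x}{d\tau}\Bigr|+\Bigl|\frac{d\ln u_x}{d\tau}\Bigr|,
\]
where the equality uses~\eqref{eq:laplace}. For $y\in Y$, the integrand is $u_y^{-1}\sum_vc_{vy}\psi_v=|d\ln u_y/d\tau|$. These derivatives do not change sign, so integration proves (a).

\medskip\noindent\textbf{All vertices.}
Let $I=\sum_vc_{jv}(1-\psi_v)$ be the current that leaves $j$. By~\eqref{eq:response}, $I=-du_j/d\tau$. Therefore
\begin{equation}\label{eq:unit}
\int_{-\infty}^{\tau_1} I\,d\tau\le1 .
\end{equation}
For $x\in X$, let $g_x=h_x+\sum_{y\in Y}c_{xy}$. Equation~\eqref{eq:laplace} becomes
\begin{equation}\label{eq:laplace2}
\sum_{x'\in X}c_{xx'}(\psi_x-\psi_{x'})=c_{jx}(1-\psi_x)-g_x\psi_x .
\end{equation}
The left sides sum to zero over $X$. Hence
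\begin{equation}\label{eq:J}
J:=\sum_{x\in X}g_x\psi_x=\sum_{x\in X}c_{jx}(1-\psi_x)\le I .
\end{equation}
The sum of the integrands of Lemma~\ref{lem:transport} over $x\in X$ is thus at most $(2I+T)/\delta$, where
\[
T=\sum_{x,x'\in X}c_{xx'}|\psi_x-\psi_{x'}|
\]
is a sum over ordered pairs. Using $u_x=2p_xh_x\le2Kg_x$, we obtain a first bound:
\begin{equation}\label{eq:B}
T\le B:=\sum_{x,x'\in X}c_{xx'}(\psi_x+\psi_{x'})\le2\sum_{x\in X}u_x\psi_x\le4KI .
\end{equation}

For a second bound, we may assume $J>0$ and discard the vertices with $\psi_x=0$. By~\eqref{eq:laplace}, these have no conductance to a vertex of positive potential. For $r,s>0$ we have $(r-s)^2\le\frac12(r+s)(r-s)(\ln r-\ln s)$. Cauchy--Schwarz therefore gives $T^2\le BD$, where
\begin{align*}
D&=\frac12\sum_{x,x'}c_{xx'}(\psi_x-\psi_{x'})(\ln\psi_x-\ln\psi_{x'})\\
&=\sum_xc_{jx}(1-\psi_x)\ln\psi_x+\sum_xg_x\psi_x\ln\frac1{\psi_x}.
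\end{align*}
The second line uses~\eqref{eq:laplace2}. By~\eqref{eq:J}, every $\psi_x$ is at most $J/\min_xg_x$, so the first sum is at most $J\ln(J/\min_xg_x)$. By Jensen's inequality, the second sum is at most $J\ln(\sum_xg_x/J)$. Moreover,
\[
\frac\delta{2K}\le h_x\le g_x\le h_x+1\le\frac1{2K\delta^2}+1 .
\]
Consequently,
\[
D\le J\ln\frac{\sum_xg_x}{\min_xg_x}\le I\ln\frac{3nK}{\delta^3},
\qquad\text{and so}\qquad
T\le2I\sqrt{K\ln(3nK/\delta^3)} .
\]
This bound, \eqref{eq:B} and~\eqref{eq:unit} prove (c) for the vertices of $X$. At most one further offline vertex, namely $j$, is changed. Finally, every changed online vertex is an old or new partner of a changed offline vertex.
\end{proof}

\subsection{The cost for one vertex}

We first record how an online vertex chooses its partner.

\begin{lemma}\label{lem:choice}
Let $y\in R$. There are numbers $\kappa_{xy}\in[u_x,1]$ such that the probabilities that $y$ is free and that $y$ is matched to $x\in N(y)$ are proportional to $a$ and $\kappa_{xy}/\lambda_x$, respectively.
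\end{lemma}

\begin{proof}
These probabilities are proportional to $aZ(G-y)$ and $Z(G-y-x)$. Put $\kappa_{xy}=\lambda_xZ(G-y-x)/Z(G-y)$. This is the probability that $x$ is free given that $y$ is free. It is at least $u_x$ by Lemma~\ref{lem:paths}(b).
\end{proof}

\begin{lemma}\label{lem:vertex}
On an online instance whose graphs are all safe, every vertex is changed at most $2K+\ln(1/\delta)$ times in expectation after its insertion.
\end{lemma}

\begin{proof}
No vertex is changed while $L$ is inserted. After that, the bounds of Lemma~\ref{lem:update}(a) telescope, by Lemma~\ref{lem:update}(b). An offline price stays in $(0,K]$ and an offline vacancy stays in $[\delta,1]$. This proves the claim for offline vertices.

For an online vertex $y$, Lemma~\ref{lem:choice} gives
\[
\frac1{u_y}=1+\sum_{x\in N(y)}\frac{\kappa_{xy}}{a\lambda_x}.
\]
The set $N(y)$ is fixed, each $\kappa_{xy}$ stays in $[\delta,1]$, and each $\lambda_x$ grows by a factor of at most $e^K$. So $u_y$ grows by a factor of at most $e^K/\delta$.
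\end{proof}

\subsection{Safety and the competitive ratio}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
History independence holds by construction. Note that $\ell\ge1$ and $\gamma\ge\ln\Delta$.

\medskip\noindent\textbf{Safety.}
Fix $x\in L$. For $y\in N(x)$ we have $Z(G-x)\ge aZ(G-x-y)$. So~\eqref{eq:rec} gives
\[
\frac1{u_x}\le1+\frac\Delta{a\lambda_x}\le1+\Delta e^{\gamma\ell-p_x}.
\]
If $u_x<\delta$, then $p_x>K=2\gamma\ell$, and the right side is at most $2$. This contradicts $\delta<1/2$. Hence every graph is safe.

Since $K=O(\Lambda^2/\eps)$ and $1/\delta=O(\sqrt\Lambda/\eps)$, parts (b) and (c) now follow from Lemmas~\ref{lem:update} and~\ref{lem:vertex}.

\medskip\noindent\textbf{Dual variables.}
For $x\in L$, let $m_x=w(x)e^{-p_x/\gamma}$, so that $1/\lambda_x=m_x^\gamma$. Define
\[
\alpha_x=w(x)-m_x,\qquad
\beta_y=\max\bigl(\{\eta\}\cup\{m_x:x\in N(y)\}\bigr).
\]
These numbers are nonnegative, and $\alpha_x+\beta_y\ge w(x)$ for every edge $xy$.

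For an offline vertex, $p_x/\gamma=(\eta/u_x)^2$. Thus $\alpha_x\le w(x)\min\{1,p_x/\gamma\}\le w(x)\eta/u_x$, which gives
\begin{equation}\label{eq:alpha}
\alpha_x\le(1-u_x)\alpha_x+\eta\,w(x).
\end{equation}

For an online vertex $y$, let the random variable $V_y$ be $m_x$ if $y$ is matched to $x$, and $\eta$ if $y$ is free. There are at most $\Delta+1$ outcomes. By Lemma~\ref{lem:choice} and safety, an outcome of value $V$ has probability proportional to $\kappa V^\gamma$ for some $\kappa\in[\delta,1]$. Its probability $\pi$ is therefore at most $V^\gamma/(\delta\beta_y^\gamma)$. Taking logarithms and averaging,
\[
\E\ln V_y\ge\ln\beta_y+\frac{\ln\delta+\E\ln\pi}\gamma
\ge\ln\beta_y-\frac1\gamma\ln\frac{\Delta+1}\delta
=\ln\beta_y-\eta .
\]
By Jensen's inequality,
\begin{equation}\label{eq:beta}
(1-\eta)\beta_y\le\E V_y\le\eta+\sum_{x\in N(y)}\Pr[xy\in M]\,m_x .
\end{equation}

\medskip\noindent\textbf{Counting.}
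Let $M^*$ be an optimal matching. Since all weights are at least $1$, we have $|M^*|\le\opt$. Summing~\eqref{eq:alpha} and~\eqref{eq:beta} over the edges of $M^*$ gives
\begin{align*}
(1-\eta)\opt
&\le\sum_{xy\in M^*}\bigl(\alpha_x+(1-\eta)\beta_y\bigr)\\
&\le2\eta\opt+\sum_{x\in L}(1-u_x)(\alpha_x+m_x)
=2\eta\opt+\E\,w(M).
\end{align*}
Hence $\E\,w(M)\ge(1-3\eta)\opt=(1-\eps)\opt$.
\end{proof}

\subsection{Sensitivity}

\begin{corollary}\label{cor:sens}
A sample from $\mu_G$ is a $(1-\eps)$-approximation in expectation. If $G$ and $G'$ differ in one vertex or one edge, then $\mu_G$ and $\mu_{G'}$ have a coupling in which $\E|M\sd M'|$ satisfies the bound of Theorem~\ref{thm:main}(b).
\end{corollary}

\begin{proof}
The size of $M\sd M'$ is at most the number of changed vertices. An edge is inserted or deleted by removing one endpoint and inserting it again.
\end{proof}

\begin{remark}
\normalfont
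One can sample from $\mu_G$, within total variation distance $\xi$, in time polynomial in $n$, $1/\eps$, $\log W$ and $1/\xi$. For given activities, matchings of each fixed size reduce to weighted perfect matchings by adding dummy vertices. These can be approximately counted and sampled in polynomial time~\cite{JSV}.

The equilibrium minimizes $\Phi$ on the box $[K\delta^2,K]^L$. There the eigenvalues of the Hessian lie between $\delta/(2K)$ and $n+1/(2K\delta^2)$, and the gradient can be estimated by sampling. Projected gradient descent thus finds the prices within any inverse-polynomial $\ell_1$ error $\xi'$. Such an error changes the probability of each matching by a factor of at most $e^{\xi'}$. We make no claim about the time needed to run the couplings.
\end{remark}

\section{A Lower Bound}

The following standard example applies even to algorithms that depend on history.

\begin{proposition}\label{prop:lower}
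Let $\eps\le1/4$ and $k=\lfloor1/(4\eps)\rfloor$. For every $(1-\eps)$-competitive algorithm, there is an unweighted instance of degree $2$ in which some update changes at least $k/4$ vertices in expectation.
\end{proposition}

\begin{proof}
Take the path $x_0,y_1,x_1,\dots,y_k,x_k$. First build it without $x_0$. Then insert $x_0$ and delete $x_k$. The graphs before and after these two updates each have a unique matching of size $k$, and the two matchings are disjoint.

On each graph, the expected size of the output is at least $k-1/4$. So the algorithm outputs the maximum matching with probability at least $3/4$. With probability at least $1/2$ it does so both times, and then all $k$ online vertices are changed. One of the two updates accounts for half of this expectation.
\end{proof}

\section{Matching Every Online Vertex}\label{sec:slack}

In hashing and load balancing, no online vertex may be left out. We say that $G$ has \emph{slack} $\eps\in(0,1]$ if $|N(A)|\ge(1+\eps)|A|$ for all $A\subseteq R$. For example, suppose that unit jobs can be placed on their allowed machines with maximum load $c$. Replacing each machine by $\lceil(1+\eps)c\rceil$ copies gives a graph with slack $\eps$.

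\begin{theorem}\label{thm:slack}
For instances in which every graph has slack $\eps$, there is a history-independent algorithm that always matches all online vertices. Each update changes $O(\eps^{-3/2}\log^{3/2}(n/\eps))$ vertices in expectation. On an online instance, every vertex is changed $O(\eps^{-1}\log^2(n/\eps))$ times in expectation.
\end{theorem}

\begin{proof}
Take $b_x=1$ and
\[
\delta=\frac\eps{12},\qquad \theta=\ln\frac\Delta{\delta^2},\qquad k=\Bigl\lceil\frac{4\ln n}\eps\Bigr\rceil,\qquad K=2k\theta .
\]

\medskip\noindent\textbf{Safety.}
We show that a graph with slack $\eps$ is safe for every $a>0$. For $0\le i\le k$, let
\[
X_i=\{x\in L:p_x>K/4+i\theta\}.
\]
Every vertex of $X_0$ has vacancy less than $2\delta$.

Fix $i<k$ and $x\in X_{i+1}$. Suppose that a neighbor $y$ of $x$ has a neighbor $x'\notin X_i$. Then $p_{x'}\le K$, so $u_{x'}\ge\delta$. Lemma~\ref{lem:choice} gives
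\[
\Pr[xy\in M]\le\frac{\Pr[xy\in M]}{\Pr[x'y\in M]}\le\frac{e^{p_{x'}-p_x}}\delta\le\frac\delta\Delta .
\]
So $x$ is matched to an online vertex $y$ with $N(y)\subseteq X_i$ with probability at least $1-3\delta$. By the slack condition, there are at most $|X_i|/(1+\eps)$ such online vertices. Therefore
\[
|X_i|\ge(1+\eps)(1-3\delta)|X_{i+1}|\ge(1+\eps/2)|X_{i+1}| .
\]
Since $(1+\eps/2)^k>n$, the set $X_k$ is empty. Thus every price is at most $K/4+k\theta\le K$.

\medskip\noindent\textbf{The limit.}
Let $a\to0$. By Hall's theorem, some matching covers $R$, so $Z(G)$ is still positive at $a=0$. The prices stay in $[K\delta^2,K]$. Each of their limit points is a critical point of the strictly convex function $\Phi$ for $a=0$, so the prices converge. Hence $\mu_G$ converges to a distribution supported on the matchings that cover $R$. The algorithm maintains this distribution.

For each update, we use a limit point of the couplings of Lemma~\ref{lem:update}. The bounds of that lemma pass to the limit. For an online vertex, this holds because $u_y/a=Z(G-y)/Z(G)$ has a positive limit, so $u_y'/u_y$ converges. The limiting bounds telescope as in Lemma~\ref{lem:vertex}. Substituting $K=O(\eps^{-1}\log^2(n/\eps))$ and $\delta=\eps/12$ gives the stated recourse.
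\end{proof}

\end{document}
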